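\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Failure of the Gidas--Spruck estimate and unbounded entire solutions for the Lane--Emden equation without a sign condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider sign-changing solutions of
$$-\Delta u=|u|^{p-1}u \qquad \text{in } B_1\setminus\{0\}\subset\R^n .$$
In the subcritical range $(n-2)p<n+2$, positive solutions and radial solutions are $O(|x|^{-2/(p-1)})$ at the origin. We show that this estimate is false for general solutions, even with a constant depending on the solution, for every $n\ge2$ and every subcritical $p>1$. Our solutions approach, one after another, infinitely many homogeneous solutions of increasing amplitude, and they can exceed the scale-invariant rate by an arbitrarily slowly growing factor. The same result holds for Hardy--H\'enon equations and for isolated boundary singularities. As a second application of the method, we prove that for $n\ge4$ and every $p>1$ the equation has an unbounded classical solution in $\R^n$.
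\end{abstract}

\section{Introduction and main results}

The description of an isolated singularity of a superlinear elliptic equation usually has two parts. One first proves that the solution grows no faster than the scaling of the equation suggests. This makes the rescaled solutions precompact, and one then identifies their limits by an energy argument. The scheme has been carried out for many equations from astrophysics and conformal geometry (see \cite{BV,Ver}).

This paper concerns the first part for the equation
\begin{equation}\label{HH}
-\Delta u=|x|^{-\alpha}|u|^{p-1}u\qquad\text{in } B_1\setminus\{0\}\subset\R^n,
\end{equation}
where $n\ge2$, $p>1$, $\alpha<2$, and $u$ is allowed to change sign. The case $\alpha=0$ is the Lane--Emden equation. The estimate in question is
\begin{equation}\label{GS}
|u(x)|\le C|x|^{-a}\quad\text{near } x=0,\qquad a:=\frac{2-\alpha}{p-1}.
\end{equation}

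Let $\alpha=0$ and $(n-2)p<n+2$. For positive solutions, \eqref{GS} and the classification of singularities are due to Lions \cite{Li}, Aviles \cite{Av} and Gidas--Spruck \cite{GS}, in different ranges of $p$. Other proofs and extensions are in \cite{BV,CGS,PQS}, the weighted case is treated in \cite{PS}, and \cite{EMSV,XY} contain recent developments. Without positivity, estimates of this type are known under substitute assumptions, such as finite Morse index \cite{BL,Fa,DDG} or radial symmetry (see \cite{BPQ} and Remark \ref{rem1} below). If the sign of the nonlinearity is reversed, the Keller--Osserman bound gives \eqref{GS} for all solutions. This is the starting point of the classification of sign-changing singularities by Chen, Matano and V\'eron \cite{CMV}.

For \eqref{HH} the constant in \eqref{GS} cannot be universal. Indeed, there are homogeneous solutions $|x|^{-a}\omega(x/|x|)$ with $\max|\omega|$ arbitrarily large, where
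\begin{equation}\label{prof}
\Delta_{\Sp^{n-1}}\omega+a(a+2-n)\omega+|\omega|^{p-1}\omega=0;
\end{equation}
see Bidaut-V\'eron and Bouhar \cite{BB} for the planar case. However, the energy argument only needs a constant that depends on $u$, and it does not use the sign of $u$. So the question is whether \emph{each individual} solution satisfies \eqref{GS} in the subcritical range. To our knowledge this has remained open for all $n\ge 2$ and all subcritical $p$. Our main result answers it in the negative.

\begin{theorem}\label{T1}
Let $n\ge2$, $\alpha<2$, $p>1$ and $(n-2)p<n+2-2\max\{\alpha,0\}$. Let $\psi$ be any function on $(0,1)$ with $\psi(r)\to+\infty$ as $r\to0$. Then \eqref{HH} has a solution $u\in C^2(\overline B_1\setminus\{0\})$, vanishing on $\partial B_1$ and odd in $x_n$, with the following properties.
\begin{itemize}
\item[$(1)$] $\displaystyle\lim_{r\to0}\ \max_{r\le|x|\le2r}|x|^a|u(x)|=+\infty$.
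\item[$(2)$] $|u(x)|\le\psi(|x|)\,|x|^{-a}$ for all small $|x|$.
\item[$(3)$] There are radii $r_j\to0$ and solutions $\omega_j$ of \eqref{prof}, whose number of nodal domains tends to infinity, such that
$$r_j^a\,u(r_jx)-|x|^{-a}\omega_j(x/|x|)\to0\qquad\text{in } C^2_{loc}(\R^n\setminus\{0\}).$$
\end{itemize}
\end{theorem}

\begin{remark}\label{rem1}
We comment on the case $\alpha=0$. Put $w=|x|^au$ and $t=-\log|x|$.
\begin{itemize}
\item[$(1)$] The theorem covers the whole subcritical range. No radial example exists there: for radial $u$, the energy $\frac12w_t^2+\frac12a(a+2-n)w^2+\frac1{p+1}|w|^{p+1}$ is nonincreasing in $t$, so \eqref{GS} holds.
\item[$(2)$] Outside this range counterexamples are elementary. For $p=\frac{n+2}{n-2}$ one takes the Kelvin transform of a periodic solution depending on one variable. For $p>\frac{n+2}{n-2}$ the energy above is nondecreasing, and $w$ is unbounded as soon as the energy is positive. Hence \eqref{GS} fails for all $n\ge2$ and $p>1$.
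\item[$(3)$] By part $(2)$ of the theorem, no weaker bound of the form $|u|\le\psi(|x|)|x|^{-a}$ with $\psi\to\infty$ implies \eqref{GS}, or implies that $u$ is asymptotically homogeneous.
\end{itemize}
\end{remark}

For positive solutions with an isolated singularity on the boundary, the analogue of \eqref{GS} was established in the subcritical range by Bidaut-V\'eron, Ponce and V\'eron \cite{BPV}. Restricting the solution of Theorem \ref{T1} to $B_1^+=B_1\cap\{x_n>0\}$ shows that their sign assumption is necessary.

\begin{corollary}\label{C1}
Let $n\ge2$, $p>1$ and $(n-2)p<n+2$. There is a classical solution of $-\Delta u=|u|^{p-1}u$ in $B_1^+$, vanishing on $\partial B_1^+\setminus\{0\}$, such that $|x|^{2/(p-1)}|u(x)|$ is unbounded.
\end{corollary}

There is a parallel question for entire solutions of
\begin{equation}\label{LE}
-\Delta u=|u|^{p-1}u\qquad\text{in }\R^n.
\end{equation}
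Sign-changing solutions are abundant. They include radial solutions, periodic solutions, and the finite energy solutions of \cite{Di,DMPP} at the critical exponent. All of these are bounded. Liouville theorems such as those of Farina \cite{Fa} are proved without assuming boundedness, but we are not aware of any earlier example of an unbounded solution.

\begin{theorem}\label{T2}
Let $n\ge4$ and $p>1$. Then \eqref{LE} has an unbounded solution $u\in C^2(\R^n)$. More precisely, $u$ depends only on $\rho=|(x_1,x_2,x_3)|$ and $x_4$, is $2\pi$-periodic in $x_4$, and satisfies
$$\lim_{R\to\infty}\ \max_{R\le\rho\le R+1}|u|=+\infty.$$
\end{theorem}

Our proof of Theorem \ref{T2} does not cover $n=2,3$. We also do not decide whether the singularity in Theorem \ref{T1} can be made arbitrarily strong.

Both theorems reduce to an elliptic equation with a drift on a cylinder. This equation has a nondecreasing Pohozaev functional, which we call the level. We need a solution whose level tends to infinity but stays finite at finite times. The Cauchy problem is ill-posed, so we use Galerkin approximations, as Fiedler, Scheel and Vishik \cite{FSV} did for bounded solutions in cylinders. We ask that a fixed linear functional vanish at $i$ widely separated times, which forces the level to cross at least $i$ critical values. This device comes from the cup-length estimates of Hofer \cite{Ho} and Floer \cite{Fl}. The Borsuk--Ulam theorem provides such a trajectory that crosses at most $i+O(1)$ critical values in total. Because the two counts agree up to a constant, the level is bounded at each fixed time independently of $i$, and we can let $i\to\infty$. The agreement of the counts rests on a uniqueness result for steady states with many nodal domains.

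That uniqueness result is proved in Section \ref{S2}. Section \ref{S3} gives the compactness of solutions with bounded level, and Section \ref{S4} contains the topological construction. Theorem \ref{T1} is proved in Section \ref{S5} and Theorem \ref{T2} in Section \ref{S6}.

Throughout, $f(s)=|s|^{p-1}s$, and $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and scalar product of $L^2$ on the sphere.

\section{Steady states on the sphere}\label{S2}

In Sections \ref{S2}--\ref{S4} we fix an integer $N\ge1$, a real number $\lambda$, and $p>1$ with
\begin{equation}\label{sub}
(N-1)p<N+3 .
\end{equation}
Thus $p$ is subcritical in dimension $N+1$, and therefore also in dimension $N$. Let $\varphi\in[0,\pi]$ be the distance from the north pole of $\Sp^N$. Let $H\subset L^2(\Sp^N)$ consist of the functions that depend only on $\varphi$ and are odd under $\varphi\mapsto\pi-\varphi$. The space $H$ has an orthonormal basis $e_1,e_2,\dots$ of eigenfunctions of the Laplacian, ordered by their eigenvalues. We put $H_d=\operatorname{span}\{e_1,\dots,e_d\}$ and denote by $P_d$ the orthogonal projection onto $H_d$. Set
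$$J(w)=\int_{\Sp^N}\Big(\frac12|\nabla w|^2-\frac\lambda2w^2-\frac{|w|^{p+1}}{p+1}\Big).$$
A \emph{steady state} is a solution $\omega\in H\cap C^2(\Sp^N)$ of $\Delta\omega+\lambda\omega+f(\omega)=0$, and $J(\omega)$ is then called a \emph{critical value}.

Let $\omega(\varphi;A)$ solve the initial value problem
\begin{equation}\label{ivp}
\omega''+(N-1)\cot\varphi\,\omega'+\lambda\omega+f(\omega)=0,\qquad\omega(0)=A,\quad\omega'(0)=0 .
\end{equation}
The quantity $\frac12\omega'^2+\frac\lambda2\omega^2+\frac1{p+1}|\omega|^{p+1}$ is nonincreasing on $[0,\pi/2]$. Hence the solution exists on this interval, and it is $C^1$ in $A$. Steady states correspond to the values of $A$ with $\omega(\pi/2;A)=0$. In the next lemma we compare $\partial_A\omega$ with the generator of scaling by means of Wronskians, as is customary in uniqueness proofs for radial solutions (cf.\ \cite{Kw}).

\begin{lemma}\label{twist}
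The number of zeros of $\omega(\cdot;A)$ in $(0,\pi/2)$ tends to infinity as $A\to\infty$. Moreover, there is $A_0>0$ such that
$$\omega'(\pi/2;A)\,\partial_A\omega(\pi/2;A)>0\qquad\text{whenever } A\ge A_0\text{ and }\omega(\pi/2;A)=0 .$$
\end{lemma}

\begin{proof}
\emph{Step 1. A change of variables.} Put
$$m=\frac2{p-1},\qquad\nu=\frac{2(N-1)}{p+3},\qquad\beta=\frac\nu m .$$
Subcriticality in dimension $N$ gives $0\le\beta<1$ and $N<2m+2$. For $A\ge1$ let $\eps=A^{-1/m}$. For $0\le y\le\pi/(2\eps)$ define
$$S(y)=\eps^{-1}\sin(\eps y),\qquad U_\eps(y)=A^{-1}\omega(\eps y;A),\qquad Y_\eps(y)=\partial_A\omega(\eps y;A).$$
Then $U_\eps''+(N-1)(S'/S)U_\eps'+\eps^2\lambda U_\eps+f(U_\eps)=0$ with $U_\eps(0)=1$, and $Y_\eps$ solves the linearized equation with $Y_\eps(0)=1$. Both have zero derivative at $0$. As $\eps\to0$, they converge in $C^1_{loc}([0,\infty))$ to $U_0$ and $Y_0=U_0+yU_0'/m$. Here $U_0$ is the radial solution of $\Delta U_0+f(U_0)=0$ in $\R^N$ with $U_0(0)=1$. We include the case $\eps=0$, $S(y)=y$, in what follows.

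Introduce
$$\sigma=\int_0^yS^{-\beta},\qquad V(\sigma)=S^\nu U_\eps,\qquad W(\sigma)=S^\nu Y_\eps .$$
With primes on $V,W,q$ denoting $d/d\sigma$, a direct computation gives
$$V''+f(V)+qV=0,\qquad W''+(f'(V)+q)W=0,$$
where $q=S^{2\beta}(q_1S^{-2}+\eps^2q_2)$, $q_1=\nu(\nu+2-N)$ and $q_2=\lambda+\nu-q_1$. Since $2y/\pi\le S\le y$, the variable $\sigma$ is comparable to $S^{1-\beta}$. Using also $\eps S\le1$ and $|dS/dy|\le1$, we get
\begin{equation}\label{q}
|q|\le C\sigma^{-2},\qquad|q'|\le C\sigma^{-3},
\end{equation}
with $C$ independent of $\eps$. Write $V_0,W_0$ for the functions with $\eps=0$. Then $(V,W)\to(V_0,W_0)$ in $C^1_{loc}((0,\infty))$ as $\eps\to0$. For $\eps=0$ we have $\sigma=y^{1-\beta}/(1-\beta)$, and therefore
\begin{equation}\label{W0}
W_0=\frac{1-\beta}m\,(\sigma V_0'+mV_0).
\end{equation}

\emph{Step 2. The energy stays away from $0$ and $\infty$.} Let $G=\frac12V'^2+\frac1{p+1}|V|^{p+1}$. We have
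\begin{equation}\label{Gid}
(G+\tfrac12qV^2)'=\tfrac12q'V^2
\end{equation}
and $V^2\le C(1+G)$. So \eqref{q} and Gronwall's lemma yield, for large $\sigma_0$,
\begin{equation}\label{G}
|G(\sigma)-G(\sigma_0)|\le C\sigma_0^{-2}(1+G(\sigma_0))\qquad\text{for }\sigma\ge\sigma_0 .
\end{equation}
In particular, the energy $G_0$ of $V_0$ has a limit $g\ge0$ at infinity.

Suppose that $g=0$, and let $M(\sigma)=\sup_{[\sigma,\infty)}|V_0|$. Integrating \eqref{Gid} to infinity gives $G_0(\sigma)\le C\sigma^{-2}M(\sigma)^2$. Hence $M^{p+1}\le C\sigma^{-2}M^2$, so that $V_0=O(\sigma^{-m})$ and $V_0'=O(\sigma^{-m-1})$. This means that $U_0=O(y^{-m})$ and $U_0'=O(y^{-m-1})$. Consider Pohozaev's identity
$$y^N\Big(\frac{U_0'^2}2+\frac{|U_0|^{p+1}}{p+1}\Big)+\frac{N-2}2y^{N-1}U_0U_0'=\Big(\frac N{p+1}-\frac{N-2}2\Big)\int_0^y\tau^{N-1}|U_0|^{p+1}d\tau .$$
The left side is $O(y^{N-2m-2})$ and tends to zero, while the right side is positive and nondecreasing. This is a contradiction, so $g>0$.

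It follows that translates of $V_0$ subconverge to a nonzero solution of $V''+f(V)=0$, which is periodic and changes sign. So $U_0$ changes sign infinitely often, and the first assertion of the lemma follows. Also, by \eqref{G}, if we fix $\sigma_0$ large and then take $\eps$ small, we have
\begin{equation}\label{Gb}
g/2\le G(\sigma)\le2g\qquad\text{for }\sigma_0\le\sigma\le\sigma_\eps,
\end{equation}
where $\sigma_\eps$ is the value of $\sigma$ at $y=\pi/(2\eps)$.

\emph{Step 3. Wronskians.} Let $Z=\sigma V'+mV$ and $[X,Y]=XY'-X'Y$, and put
$$K_0=[V',Z],\qquad K_1=[V',W],\qquad K_2=[Z,W].$$
The operator $d^2/d\sigma^2+f'(V)+q$ maps $V'$ to $-q'V$ and $Z$ to $-(\sigma q'+2q)V$. Hence
$$K_1'=q'VW,\qquad K_2'=(\sigma q'+2q)VW .$$
We also have the algebraic identities
$$K_0=2(1+m)G+mqV^2,\qquad K_0W=K_1Z-K_2V'.$$
By \eqref{q} and \eqref{Gb}, $K_0\ge g$ on $[\sigma_0,\sigma_\eps]$ if $\sigma_0$ is large. For $\eps=0$, \eqref{W0} gives $K_2=0$ and $K_1=\frac{1-\beta}mK_0>0$ at $\sigma_0$. So for small $\eps$ the inequality
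\begin{equation}\label{cone}
|K_2|<\sigma K_1/2
\end{equation}
holds at $\sigma_0$. As long as it holds, we have $|W|\le C\sigma K_1$. Therefore $|K_1'|\le C\sigma^{-2}K_1$ and $|K_2'|\le C\sigma^{-1}K_1$, with $C$ independent of $\sigma_0$ and $\eps$. Thus
$$(\sigma K_1/2\pm K_2)'\ge(1/2-C/\sigma)K_1>0,$$
provided that $\sigma_0$ was chosen larger than $2C$. So \eqref{cone} persists up to $\sigma_\eps$.

At a zero of $V$ we have $(1+m)V'W=\sigma K_1-K_2$, which is positive by \eqref{cone}. At such a point $V'W$ has the sign of $\omega'\,\partial_A\omega$. This proves the second assertion.
\end{proof}

\begin{proposition}\label{steady}
There are numbers $0<b_0<\gamma_1<b_1<\gamma_2<b_2<\cdots$, tending to infinity, with the following properties.
\begin{itemize}
\item[$(1)$] The critical values in $[b_0,\infty)$ are exactly $\gamma_1,\gamma_2,\dots$. The set $\cS_k$ of steady states with $J=\gamma_k$ is finite.
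\item[$(2)$] Two elements of $\bigcup_k\cS_k$ with the same number of zeros in $(0,\pi/2]$ agree up to sign. For each $\omega\in\bigcup_k\cS_k$, the operator $\Delta+\lambda+f'(\omega)$ has trivial kernel in $H$.
\item[$(3)$] For each $k$ and all large $d$, there is a $k$-dimensional subspace of $H_d$ on which $J\le b_k$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\omega=\varrho\cos\theta$ and $-\omega'=\varrho\sin\theta$, with $\varrho>0$ and $\theta(0)=0$. Let $\Theta(A)=\theta(\pi/2;A)$. At each zero of $\omega$ we have $\theta'=1$. So $A>0$ gives a steady state with exactly $k$ zeros in $(0,\pi/2]$ if and only if $\Theta(A)=(k-\frac12)\pi$. At such an $A\ge A_0$, Lemma \ref{twist} gives $\Theta'(A)=\omega'\partial_A\omega/\varrho^2>0$. Hence $\Theta$ takes each of these values at most once on $[A_0,\infty)$. Since $\Theta(A)\to\infty$, the steady states with $A\ge A_0$ form a sequence with $A\to\infty$, and their numbers of zeros are pairwise different.

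Every steady state satisfies $J(\omega)=(\frac12-\frac1{p+1})\int|\omega|^{p+1}$. A bound on $J(\omega)$ therefore bounds $\omega$ in $H^1$, and then in $L^\infty$ by subcritical regularity. So $J\to\infty$ along our sequence. On the other hand, $J$ is bounded on the steady states with $|A|\le A_0$. Choose a noncritical $b_0>0$ above this bound, list the larger critical values as $\gamma_k$, and choose $b_k\in(\gamma_k,\gamma_{k+1})$. This gives $(1)$ and the first part of $(2)$. An element of the kernel in $(2)$ is a multiple of $\partial_A\omega$ that vanishes at $\pi/2$, so it is zero by Lemma \ref{twist}.

For $(3)$, choose one element from each of $\cS_1,\dots,\cS_k$. By $(2)$, one of them, say $\omega$, has $l\ge k$ nodal intervals in $[0,\pi/2)$. Restricting $\omega$ to each interval and its mirror image, we obtain $\phi_1,\dots,\phi_l\in H\cap H^1$ with essentially disjoint supports. Testing the equation of $\omega$ with $\phi_i$ gives $Q(\phi_i)=\int|\phi_i|^{p+1}$, where $Q(\phi)=\int(|\nabla\phi|^2-\lambda\phi^2)$. Hence $\max_{s\in\R}J(s\phi_i)=J(\phi_i)>0$. So on $F=\operatorname{span}\{\phi_1,\dots,\phi_k\}$ we have
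$$J\le\sum_{i=1}^lJ(\phi_i)=J(\omega)\le\gamma_k .$$
Finally,
$$\max_{s\in\R}J(s\phi)=\Big(\frac12-\frac1{p+1}\Big)\Big(\frac{\max\{Q(\phi),0\}}{\|\phi\|_{L^{p+1}}^2}\Big)^{\frac{p+1}{p-1}}$$
is continuous on $H^1\setminus\{0\}$, and $P_d$ converges in $H^1$ to the identity, uniformly on the unit sphere of $F$. So $P_dF$ has the required properties for large $d$.
\end{proof}

\section{Compactness of solutions with bounded level}\label{S3}

Let $c\ge0$ be a smooth function on an interval $I$. From now on, primes on $w$ denote $\partial_t$. By a \emph{solution} we mean a function $w\in C^2(I\times\Sp^N)$ with $w(t)\in H$ and
\begin{equation}\label{E}
w''+c(t)w'+\Delta w+\lambda w+f(w)=0 .
\end{equation}
By a \emph{$d$-solution} we mean a function $w\in C^2(I;H_d)$ that satisfies \eqref{E} with $P_df(w)$ in place of $f(w)$. Solutions are also called $\infty$-solutions. In either case the \emph{level}
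$$L(t)=J(w(t))-\tfrac12\|w'(t)\|^2$$
satisfies
\begin{equation}\label{mono}
L'=c\,\|w'\|^2\ge0 .
\end{equation}
Put $Y=\frac12\|w\|^2$ and $P=\int_{\Sp^N}|w|^{p+1}$. Testing the equation with $w$ gives
\begin{equation}\label{vir}
Y''+cY'+\frac{p-1}{p+1}P=2\|w'\|^2+2L .
\end{equation}
By the definition of $L$ we also have
\begin{equation}\label{grad}
\|\nabla w\|^2=2L+\|w'\|^2+\lambda\|w\|^2+\frac2{p+1}P .
\end{equation}
Since $-J$ is coercive on $H_d$, \eqref{mono} shows that $d$-solutions with $d<\infty$ exist globally forward in time.

\begin{lemma}\label{comp}
Let $I$ be an open interval, and let $w_j$ be $d_j$-solutions with coefficients $c_j$, defined on each compact subinterval of $I$ for large $j$. Assume that $d_j\to\infty$ (the value $\infty$ is allowed) and that $c_j\to c$ in $C^1_{loc}(I)$ with $c$ smooth. Assume also that $\sup|L_j|$ and $\int\|w_j'\|^2dt$ are bounded on every compact subinterval.
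\begin{itemize}
\item[$(1)$] A subsequence converges in $H^1_{loc}(I\times\Sp^N)$ and in $C_{loc}(I;H)$ to a solution $w$, and $L_j\to L$ locally uniformly. If all $d_j=\infty$, the convergence holds in $C^2_{loc}$.
\item[$(2)$] The same is true for $I=[0,T)$, $T\le\infty$, if $c_j=c$ is constant and $w_j(0)=0$. In this case $w(0)=0$ and $w_j'(0)\to w'(0)$ in $H$.
\end{itemize}
\end{lemma}

If $c$ is positive, the bound on $\int\|w_j'\|^2dt$ follows from the bound on $L_j$ by \eqref{mono}.

\begin{proof}
We use the test function method of \cite{MP}. Let $0\le\zeta\in C_c^\infty(I)$ and $\kappa=2(p+1)/(p-1)$, so that $\kappa-2=2\kappa/(p+1)$. Multiply \eqref{vir} by $\zeta^\kappa$ and integrate by parts. Writing $P$ and $Y$ for the quantities associated with $w_j$, we obtain
$$\int\zeta^\kappa P\,dt\le C+C\int\zeta^{\kappa-2}Y\,dt\le C+C\Big(\int\zeta^\kappa P\,dt\Big)^{2/(p+1)} .$$
So $w_j$ is bounded in $L^{p+1}_{loc}$, and by \eqref{grad} it is bounded in $H^1_{loc}(I\times\Sp^N)$. By \eqref{sub}, a subsequence converges to some $w$ weakly in $H^1_{loc}$ and strongly in $L^{p+1}_{loc}$.

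We pass to the limit in the equation tested with $\zeta(t)e_i$. Since $w$ and $f(w)$ have the symmetries defining $H$, it follows that $w$ is a weak solution of \eqref{E}. By the subcritical bootstrap and the Schauder estimates \cite{GT}, $w$ is a classical solution. The same estimates give convergence in $C^2_{loc}$ when $d_j=\infty$.

Testing with $\zeta^2w_j$ gives
$$\int\zeta^2\big(\|w_j'\|^2+\|\nabla w_j\|^2\big)dt=\int\Big(\zeta^2(\lambda\|w_j\|^2+P)+(c_j\zeta^2-2\zeta\zeta')(w_j',w_j)\Big)dt .$$
The right side converges to the corresponding expression for $w$, which satisfies the same identity. Thus $w_j\to w$ strongly in $H^1_{loc}$, and hence in $C_{loc}(I;H)$. It also follows that $L_j\to L$ in $L^1_{loc}$. Since $L_j$ is monotone and $L$ is continuous, this convergence is locally uniform. This proves $(1)$.

In case $(2)$ we may take $\zeta(0)\ne0$, because all boundary terms vanish when $w_j(0)=0$. So the convergence in $H^1$ holds up to $t=0$, and $w$ is $C^2$ up to $t=0$ by boundary regularity. For a fixed $t\in(0,T)$,
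$$-\tfrac12\|w_j'(0)\|^2=L_j(0)=L_j(t)-c\int_0^t\|w_j'\|^2\longrightarrow L(0)=-\tfrac12\|w'(0)\|^2 .$$
For each $i$, the functions $(w_j',e_i)$ converge in $L^2(0,t)$, and by the equation their derivatives converge in $L^1(0,t)$. So they converge uniformly, and $w_j'(0)\to w'(0)$ weakly. Since the norms converge, the convergence is strong.
\end{proof}

\section{Solutions with unbounded level}\label{S4}

Let $c$ be a smooth positive function on $(0,\infty)$. We say that $w$ \emph{lies in the $k$-th band} on an interval if $b_{k-1}\le L\le b_k$ there. Our construction requires two hypotheses.
\begin{itemize}
\item[(T)] For all $k\ge1$, $T\ge1$ and $\eta>0$ there is $s_0>T$ with the following property. Every solution that lies in the $k$-th band on $(T,\infty)$ satisfies $\operatorname{dist}_H(w(s),\cS_k)\le\eta$ for all $s\ge s_0$.
\item[(S)] There is an integer $k_0$ such that for every $d>k_0$ there is a family of $d$-solutions $w_v$ on $(0,\infty)$, indexed by the points $v$ of a sphere of dimension $d-k_0-1$. For each $t$ the map $v\mapsto w_v(t)$ is odd and continuous. The levels satisfy $L_v\ge-1$ on $(0,\infty)$ and $L_v(1)\ge b_0$.
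\end{itemize}
The set $\bigcup_k\cS_k$ is countable and does not contain $0$. By Baire's theorem we can therefore fix a bounded linear functional $\ell$ on $H$ that vanishes at none of its points.

\begin{lemma}\label{cross}
Assume {\rm(T)}. For all $k\ge1$ and $T\ge1$ there are times $T<s<T'$ and an integer $d_*$ such that every $d$-solution with $d\ge d_*$ that lies in the $k$-th band on $[T,T']$ satisfies $\ell(w(s))\ne0$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ so that $\ell\ne0$ within distance $\eta$ of the finite set $\cS_k$, and let $s=s_0$ be given by (T). Suppose that no $T'$ and $d_*$ work. Then there are $d_j$-solutions $w_j$ in the $k$-th band on $[T,T_j']$, with $d_j\to\infty$, $T_j'\to\infty$ and $\ell(w_j(s))=0$. Lemma \ref{comp} gives a solution $w$ in the $k$-th band on $(T,\infty)$ with $\ell(w(s))=0$. This contradicts (T).
\end{proof}

Note that the conclusion remains true if $T'$ is increased.

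\begin{proposition}\label{main}
Assume {\rm(T)} and {\rm(S)}, put $k_1=k_0+1$, and let $\Lambda_j\ge1$, $j\ge1$, be arbitrary. There are times $1=T_0<T_1<\cdots$ with $T_j-T_{j-1}\ge\Lambda_j$, and a sequence of $d_i$-solutions $w_i$ from the families in {\rm(S)} with $d_i\to\infty$, such that
\begin{equation}\label{upper}
L_i\le b_{j+k_1}\quad\text{on }(0,T_j]\qquad\text{for }0\le j\le i .
\end{equation}
A subsequence converges on $(0,\infty)$, in the sense of Lemma \ref{comp}, to a solution $w$ with $L(t)\to+\infty$ as $t\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of the times.} Suppose that $T_{j-1}$ is defined. Apply Lemma \ref{cross} with $k=j+k_1$ and $T=T_{j-1}$. It gives $s_j$, $T_j$ and $d_{*,j}$, and we may assume that $T_j\ge T_{j-1}+\Lambda_j$.

\emph{Step 2. Borsuk--Ulam.} Fix $i\ge1$. By Proposition \ref{steady}$(3)$, we can choose $d=d_i\ge\max\{d_{*,1},\dots,d_{*,i}\}$ so that $H_d$ contains a subspace $F$ of dimension $i+k_1$ on which $J\le b_{i+k_1}$. Let $\Pi$ be the orthogonal projection of $H_d$ onto the orthogonal complement of $F$ in $H_d$. The map
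$$v\longmapsto\big(\ell(w_v(s_1)),\dots,\ell(w_v(s_i)),\ \Pi w_v(T_i)\big)$$
is odd and continuous. It takes values in a space of dimension $i+(d-i-k_1)=d-k_0-1$, which is the dimension of the sphere in (S). By the Borsuk--Ulam theorem it has a zero. Call the corresponding $d_i$-solution $w_i$. Then $\ell(w_i(s_j))=0$ for $1\le j\le i$. Also $w_i(T_i)\in F$, so that
$$L_i(T_i)\le J(w_i(T_i))\le b_{i+k_1}.$$

\emph{Step 3. Backward induction.} Suppose that $L_i(T_j)\le b_{j+k_1}$ for some $1\le j\le i$. If $L_i(T_{j-1})\ge b_{j+k_1-1}$, then by monotonicity $w_i$ lies in the $(j+k_1)$-th band on $[T_{j-1},T_j]$. By Step 1 this is incompatible with $\ell(w_i(s_j))=0$. Hence $L_i(T_{j-1})<b_{j-1+k_1}$, and \eqref{upper} follows by induction.

\emph{Step 4. The limit.} By \eqref{upper} and (S), the levels $L_i$ are locally bounded. Lemma \ref{comp} gives a limit solution $w$ with $L\ge b_0$ on $[1,\infty)$ and $\ell(w(s_j))=0$ for all $j$. Suppose that $L$ is bounded. Being monotone, it eventually stays in one interval $[b_{k-1},b_k]$. Then (T) gives $\operatorname{dist}_H(w(s_j),\cS_k)\to0$. This is impossible, because $\ell$ does not vanish on the finite set $\cS_k$. Hence $L(t)\to+\infty$.
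\end{proof}

\section{Isolated singularities}\label{S5}

Let $n$, $p$ and $\alpha$ be as in Theorem \ref{T1}. Under the substitution
\begin{equation}\label{EF}
u(x)=|x|^{-a}\,w(-\log|x|,\,x/|x|),
\end{equation}
equation \eqref{HH} becomes \eqref{E} with
$$N=n-1,\qquad c=2a+2-n,\qquad\lambda=a(a+2-n).$$
We take $e_n$ as the north pole. The assumptions of the theorem say precisely that \eqref{sub} holds and that the constant $c$ is positive.

\begin{lemma}\label{TA}
If $c$ is a positive constant, then {\rm(T)} holds.
\end{lemma}

\begin{proof}
Otherwise there are solutions $w_j$ in the $k$-th band on $(T,\infty)$ and times $s_j\to\infty$ with $\operatorname{dist}_H(w_j(s_j),\cS_k)>\eta$. By Lemma \ref{comp}, $w_j(s_j+\cdot)$ subconverges to a solution $w$ in the $k$-th band on $\R$, and $w(0)\notin\cS_k$.

By \eqref{mono}, $\int_\R\|w'\|^2dt<\infty$. So Lemma \ref{comp} shows that the translates $w(\cdot\pm j)$ subconverge to steady states. Thus $L(-\infty)$ and $L(+\infty)$ are critical values in $[b_{k-1},b_k]$, and both equal $\gamma_k$. By \eqref{mono} we get $w'\equiv0$, so $w(0)\in\cS_k$. This is a contradiction.
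\end{proof}

\begin{lemma}\label{SA}
Let $c$ be a positive constant. If $k_0$ is large, then {\rm(S)} holds for the $d$-solutions with
$$w_v(0)=0,\qquad w_v'(0)=v\in H_d\cap H_{k_0}^\perp,\qquad\|v\|=1 .$$
\end{lemma}

\begin{proof}
Oddness and continuity are clear, and $L_v\ge L_v(0)=-\frac12$. Suppose that the inequality $L_v(1)\ge b_0$ fails for arbitrarily large $k_0$. Then there are $d_j$-solutions $w_j$ with $d_j\to\infty$, $w_j(0)=0$ and $-\frac12\le L_j\le b_0$ on $[0,1]$, such that the unit vectors $w_j'(0)$ tend weakly to $0$. By Lemma \ref{comp}$(2)$, a subsequence of $w_j'(0)$ converges strongly. This is a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{T1}.} We first choose the numbers $\Lambda_j$, using two consequences of Lemma \ref{comp} for solutions.

First, for each $b$ there is $M(b)$ such that $\|w(t)\|_{L^\infty}\le M(b)$ whenever $b_0\le L\le b$ on $(t-1,t+1)$. We require $\Lambda_j\ge1$ to be so large that
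\begin{equation}\label{L1}
\psi(e^{-t})\ge M(b_{j+k_1+2})\qquad\text{for }t\ge\Lambda_j .
\end{equation}

Second, suppose that $b_0\le L\le b_{j+k_1}$ on an interval of large length $\Lambda$. By \eqref{mono}, there is a subinterval of length $2j+2$ on which $\int\|w'\|^2dt\le C_j/\Lambda$. Let $t_j$ be its midpoint. By Lemma \ref{comp} and an argument by contradiction, if $\Lambda$ is large enough in terms of $j$, there is a steady state $\omega_j$ with
\begin{equation}\label{L2}
\|w(t_j+\cdot)-\omega_j\|_{C^2([-j,j]\times\Sp^N)}+|L(t_j)-J(\omega_j)|\le1/j .
\end{equation}
We require $\Lambda_j$ to be large enough for this as well.

Now apply Proposition \ref{main}, whose hypotheses hold by Lemmas \ref{TA} and \ref{SA}. By Lemma \ref{comp}$(2)$, the limit $w$ is a solution on $[0,\infty)$ with $w(0)=0$. So \eqref{EF} defines a solution $u\in C^2(\overline B_1\setminus\{0\})$ of \eqref{HH} that vanishes on $\partial B_1$ and is odd in $x_n$. We have $b_0\le L\le b_{j+k_1}$ on $[1,T_j]$, and $L(t)\to+\infty$.

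Suppose that $(1)$ fails. Then $w$ is uniformly bounded on a sequence of cylinders $[\tau_j,\tau_j+\log2]\times\Sp^N$ with $\tau_j\to\infty$. Interior gradient estimates then bound $L$ at the midpoints of these intervals, which contradicts $L\to+\infty$. This proves $(1)$.

Let $t\in[T_j,T_{j+1}]$ with $j\ge1$. Then $(t-1,t+1)\subset[1,T_{j+2}]$ and $t\ge\Lambda_j$. So \eqref{L1} gives $\|w(t)\|_{L^\infty}\le\psi(e^{-t})$, which is $(2)$.

Finally, \eqref{L2} holds for some $t_j\in(T_{j-1},T_j)$. Since $L(t_j)\to\infty$, we have $J(\omega_j)\to\infty$. By Proposition \ref{steady}$(2)$, the number of nodal domains of $\omega_j$ tends to infinity. This gives $(3)$ with $r_j=e^{-t_j}$. \hfill$\square$

\medskip
\noindent{\it Proof of Corollary \ref{C1}.} Take $\alpha=0$ in Theorem \ref{T1} and restrict $u$ to $B_1^+$. \hfill$\square$

\section{Unbounded entire solutions}\label{S6}

A function $u=w(\rho,x_4)$ that is $2\pi$-periodic in $x_4$ solves \eqref{LE} in $\{\rho>0\}$ if $w$ solves \eqref{E} with
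\begin{equation}\label{B}
N=1,\qquad\lambda=0,\qquad c(t)=2/t,\qquad t=\rho,\quad \varphi=x_4 .
\end{equation}
Condition \eqref{sub} now holds for every $p>1$. The new difficulty is that $c(t)\to0$, so convergence of the level does not immediately make $w'$ small. We overcome this by showing that the level converges faster than $1/t$. The tool is a gradient inequality in the spirit of \cite{Si}, for which we need a nearly optimal constant.

\begin{lemma}\label{TB}
In the case \eqref{B}, {\rm(T)} holds.
\end{lemma}

\begin{proof}
Fix $k$ and $T$, and let $w$ be a solution in the $k$-th band on $(T,\infty)$. All constants and thresholds below are independent of $w$. Put
$$D(t)=\int_{t-1}^{t+1}\|w'\|^2d\tau,\qquad e(t)=\gamma_k-L(t),\qquad\vartheta=\min\{p-1,1\}.$$
Apply Lemma \ref{comp} on $(-1,1)$ with $c_j=2/(t_j+\cdot)\to0$. Arguing by contradiction, we find for every $\eta\in(0,1)$ numbers $\delta>0$ and $t_0>T+1$ such that
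\begin{equation}\label{near}
t\ge t_0,\ D(t)\le\delta\quad\Longrightarrow\quad\|w-\omega\|_{C^2([t-\frac12,t+\frac12]\times\Sp^1)}\le\eta\ \text{ for some }\omega\in\cS_k .
\end{equation}
It is therefore enough to prove that $D(t)\to0$ uniformly in $w$.

\emph{Step 1. $e(t)$ decreases to $0$, uniformly in $w$.} By \eqref{mono}, $\int_T^\infty\|w'\|^2d\tau/\tau\le b_k/2$. Since $\int^\infty d\tau/\tau=\infty$, there is $R=R(\delta,t_0)$ such that $D(t)\le\delta$ for some $t\in[t_0,R]$. At this time $|e(t)|\le C\eta$ by \eqref{near}. As $\eta$ is arbitrary, $t_0$ may be increased, and $e$ is nonincreasing, we get $e(\infty)=0$. Hence $0\le e\le C\eta$ on $[R,\infty)$.

\emph{Step 2. If $\eta$ is small, then in the situation of \eqref{near}}
\begin{equation}\label{coer}
\|w(t)-\omega\|^2\le CD(t),
\end{equation}
\emph{with $C$ independent of $\eta$.} Fix $0\le\chi\in C_c^\infty(-\frac12,\frac12)$ with $\int\chi=1$, and let $\bar w=\int\chi(\tau-t)w(\tau)d\tau$. Then $\|w(\tau)-\bar w\|\le D(t)^{1/2}$ for $|\tau-t|\le\frac12$. Average \eqref{E} against $\chi(\cdot-t)$ and integrate the term $w''$ by parts. Since $w$ is bounded on this interval, we obtain
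$$\|\Delta\bar w+f(\bar w)\|\le CD(t)^{1/2}.$$
On the other hand,
$$\Delta\bar w+f(\bar w)=(\Delta+f'(\omega))(\bar w-\omega)+O(\eta^\vartheta)|\bar w-\omega|.$$
The operator $\Delta+f'(\omega)$ has compact resolvent, and by Proposition \ref{steady}$(2)$ it has a bounded inverse on $H$. So $\|\bar w-\omega\|\le CD(t)^{1/2}$ for small $\eta$, and \eqref{coer} follows.

\emph{Step 3. There are $\Lambda$ and $t_1$ such that}
\begin{equation}\label{loj}
\int_t^{t+\Lambda}\|w'\|^2d\tau\ge\frac34\,\Lambda\,e(t+\Lambda)\qquad\text{for }t\ge t_1 .
\end{equation}
We will fix $\eta$ small and $\Lambda$ large, then $\delta$ and $t_0$ by \eqref{near}, and finally $t_1\ge t_0$ large. If the integral in \eqref{loj} exceeds $\delta$, then \eqref{loj} holds for large $t_1$ by Step 1.

Otherwise $D\le\delta$ on $I=[t+1,t+\Lambda-1]$. Since $\cS_k$ is finite and $\eta$ is small, \eqref{near} holds on $I$ with a single $\omega$. Put $\xi=w-\omega$ and $X=\frac12\|\xi\|^2$. By \eqref{coer},
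\begin{equation}\label{X}
\int_IX\,d\tau\le C\int_t^{t+\Lambda}\|w'\|^2d\tau .
\end{equation}
Taylor's formula at the critical point $\omega$ gives
$$J'(w)\xi=2(J(w)-\gamma_k)+O(\eta^\vartheta)X=\|w'\|^2-2e+O(\eta^\vartheta)X .$$
Testing \eqref{E} with $\xi$, we therefore find
$$X''+\frac2\tau X'=\|w'\|^2+J'(w)\xi=2\|w'\|^2-2e+O(\eta^\vartheta)X\qquad\text{on }I.$$
For large $\Lambda$, choose $\zeta\in C_c^\infty(I)$ with $0\le\zeta\le1$, $\int\zeta\ge\frac9{10}\Lambda$ and $|\zeta'|+|\zeta''|\le C/\Lambda$. Multiply the last identity by $\zeta$, integrate by parts, and use \eqref{X}. This gives
$$\frac9{10}\Lambda\,e(t+\Lambda)\le\int_I\zeta e\,d\tau\le\Big(1+C\big(\Lambda^{-1}+t^{-1}+\eta^\vartheta\big)\Big)\int_t^{t+\Lambda}\|w'\|^2d\tau .$$
We choose the parameters so that the factor on the right is at most $6/5$, and \eqref{loj} follows.

\emph{Step 4. Decay.} By \eqref{mono} and \eqref{loj}, for large $t$,
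$$e(t)\ge\Big(1+\frac{3\Lambda}{2(t+\Lambda)}\Big)e(t+\Lambda)\ge\Big(\frac{t+\Lambda}t\Big)^{5/4}e(t+\Lambda).$$
Iterating, we obtain $e(t)\le Ct^{-5/4}$. Using \eqref{mono} once more,
$$D(t)\le\frac{t+1}2\,e(t-1)\le Ct^{-1/4}.$$
In view of \eqref{near}, this proves (T).
\end{proof}

\noindent{\it Proof of Theorem \ref{T2}.} It suffices to treat $n=4$, since a solution in $\R^4$ can be extended as a constant in the remaining variables.

We first check (S). For $v\in H_d$, let $w_v$ be the $d$-solution with $w_v(0)=v$ and $w_v'(0)=0$. It is obtained by the contraction principle from
$$w(t)=v-\int_0^t\Big(\tau-\frac{\tau^2}t\Big)\big(\Delta w+P_df(w)\big)(\tau)\,d\tau .$$
It is $C^2$ up to $t=0$, it exists for all $t>0$, and it is odd and continuous in $v$. Here $e_i$ is a multiple of $\cos((2i-1)\varphi)$, so $\|v\|_{L^\infty}\le Ck_0^{-1/2}\|\nabla v\|$ on $H_d\cap H_{k_0}^\perp$. Hence, for large $k_0$, we have $J\ge b_0$ on the sphere
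$$\{v\in H_d\cap H_{k_0}^\perp:\ \|\nabla v\|^2=4b_0\}.$$
For such $v$ we get $L_v\ge L_v(0)=J(v)\ge b_0$, so (S) holds.

By Lemma \ref{TB}, Proposition \ref{main} applies with $\Lambda_j=1$. It gives $w_i\to w$ on $(0,\infty)$ with $L(t)\to+\infty$. The function $u=w(\rho,x_4)$ solves \eqref{LE} away from the axis $\{\rho=0\}$. We claim that the axis is removable.

On $[0,2]$ we have $b_0\le L_i\le C$, so \eqref{mono} gives
$$\int_0^2\|w_i'\|^2\,\frac{dt}t\le C .$$
Since $w_i(1)$ converges in $H$, it follows that $\|w_i(t)\|\le C$ on $[0,2]$. Let $0<\delta<1$, and let $0\le\zeta\in C^\infty([0,2])$ equal $1$ on $[0,1]$ and vanish near $2$. For $Y=\frac12\|w_i\|^2$, integration by parts gives
$$\Big|\int_0^2t^\delta\zeta\Big(Y''+\frac2tY'\Big)dt\Big|\le C\int_0^2t^{\delta-1}\|w_i'\|\,dt\le C\Big(\int_0^2t^{2\delta-1}dt\Big)^{1/2}\le C_\delta .$$
Combining this with \eqref{vir} and \eqref{grad}, we obtain
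$$\int_0^1t^\delta\big(\|w_i'\|^2+\|\nabla w_i\|^2\big)dt\le C_\delta\qquad\text{for every }\delta\in(0,1).$$
By H\"older's inequality, $w_i$ is bounded in $W^{1,s}((0,1)\times\Sp^1)$ for every $1\le s<2$. This domain is two-dimensional, so $w_i$ is bounded in every $L^q$ with $q<\infty$. Consequently $u\in L^q_{loc}(\R^4)$ for all $q<\infty$.

The axis has codimension three. Cutting off a test function at distance $r$ from the axis therefore produces an error $O(r^{-2+3(1-1/q)})$, which tends to zero for $q>3$. Thus $u$ solves \eqref{LE} in $\R^4$ in the sense of distributions, and $f(u)\in L^q_{loc}$ for all $q<\infty$. By elliptic regularity, $u\in C^2(\R^4)$.

Finally, suppose that $u$ is uniformly bounded on a sequence of shells $\{R_j\le\rho\le R_j+1\}$ with $R_j\to\infty$. Interior gradient estimates then bound $L(R_j+\frac12)$, which contradicts $L(t)\to+\infty$. This completes the proof. \hfill$\square$

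\end{document}
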